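\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\a{\mathfrak{a}}
\def\R{{\bf R}}
\def\id{{\rm id}}
\def\al{{\alpha_\lambda}}
\def\bl{{\beta_\lambda}}
\def\gl{{\gamma_\lambda}}
\def\apx{{\alpha_{X^+}}}
\def\bpx{{\beta_{X^+}}}
\def\gpx{{\gamma_{X^+}}}

\begin{document}

\begin{center}
{\bf A short proof of the sharp estimates for the Dunkl kernel\\
for $A_2$ and for all root systems}\\[10mm]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Abstract}
We give a short proof of the sharp estimates of Graczyk and Sawyer for the $A_2$ Dunkl kernel. It works directly with the equations defining the kernel and needs no integral formula, special function or algebraic identity. The same argument gives sharp estimates of the Dunkl kernel and of the Dunkl heat kernel for every root system.

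\section{Introduction}

The Dunkl kernel $E_k(X,\lambda)$ is the exponential function of Dunkl analysis. We are interested in estimating it from above and from below by the same expression, uniformly in $X$ and $\lambda$. By formula \eqref{heatR}, this also determines the size of the Dunkl heat kernel.

Let $\Sigma$ be a root system in a Euclidean space $\a$, with reflections $\sigma_\alpha$ and reflection group $W$, and let $k\colon\Sigma\to(0,\infty)$ be $W$-invariant. Write $\alpha_X=\langle\alpha,X\rangle$. For $\lambda\in\a$, the function $E_k(\cdot,\lambda)$ is the unique analytic function with $E_k(0,\lambda)=1$ and
\begin{equation}\label{def}
\partial_\xi E_k(X,\lambda)=\langle\lambda,\xi\rangle\,E_k(X,\lambda)
+\sum_{\alpha>0}k(\alpha)\,\frac{\alpha_\xi}{\alpha_X}\,
\bigl(E_k(\sigma_\alpha X,\lambda)-E_k(X,\lambda)\bigr),\qquad \xi\in\a.
\end{equation}

The sharp estimate in rank 1 is in \cite{ABDH}. The system $A_2$ was settled by Graczyk and Sawyer \cite{GS}. They turn a formula of Amri into a double integral with a positive integrand, and estimate this integral chamber by chamber, with several subcases. Anker and Trojan \cite{AT} gave a second proof, valid for all dihedral systems. They construct explicit rational barriers for the equation \eqref{def} restricted to rays. The verification of these barriers rests on an identity between symmetric polynomials attached to the rotations and to the reflections of the dihedral group.

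For general root systems, Dziuba\'nski and Hejna \cite{DH} proved two-sided heat kernel bounds whose exponential factors do not match. Langen \cite{Langen} recently obtained upper bounds for $E_k(X,\lambda)$ with the exact exponential factor, for regular $\lambda$ and with a constant depending on $\lambda$. The $W$-invariant kernel of $A_n$ was estimated sharply in \cite{GSn}.

In this paper, we prove the estimates of Graczyk and Sawyer (Theorem \ref{sharp}) by separating two questions. We first estimate the \emph{ratios} $E_k(wX,\lambda)/E_k(X,\lambda)$, using a maximum principle. Constant factors may be lost freely here, so no exact barrier is needed. We then find the size of $E_k$ in the positive Weyl chamber by integrating \eqref{def} along a broken line. Neither step depends on the root system, and we obtain a sharp estimate for all root systems (Theorem \ref{general}), which to our knowledge is new. The cases listed in Theorem \ref{sharp} appear only when this estimate is written out for $A_2$.

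\begin{remark}
Several ingredients come from earlier work. Viewing \eqref{def} as a system of ordinary differential equations indexed by $W$ is classical \cite{deJeu,RdJ}, and a maximum principle for this system is the basis of \cite{AT}. Our factor $\Lambda_w$ is a modification of the one in \cite{DH}, where descending chains and a heat kernel version of \eqref{neighbor} also occur. Lemma \ref{shift} is an immediate consequence of R\"osler's positivity theorem \cite{Rpos}; we prove it directly. The broken line of Section \ref{sec:pos} and its property \eqref{moving} are essentially those of \cite[Section 4]{Langen}, where an induction of Clerc is adapted. What we add is the proof of Lemma \ref{orbit} and the observation that \eqref{key} holds along this line, uniformly in $\lambda$.
\end{remark}

\section{Basic notation and definitions}

The root system $\Sigma$ is reduced, not necessarily crystallographic, and spans $\a$. We normalize it by $|\alpha|^2=2$, so that $\sigma_\alpha X=X-\alpha_X\,\alpha$. We put $n=\dim\a$, $N=|W|$ and $\kappa=\sum_{\alpha>0}k(\alpha)$. The open positive Weyl chamber is $C^+$, and $X^+$ is the point of the orbit $WX$ lying in $\overline{C^+}$. We write $f\lesssim g$ if $f\le Cg$ with $C$ depending only on $\Sigma$ and $k$, and $f\asymp g$ if $f\lesssim g\lesssim f$.

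For $A_2$, we have $\a=\{X\in\R^3\colon x_1+x_2+x_3=0\}$, $W=S_3$, and $k>0$ is a constant. In statements specific to $A_2$, the letters $\alpha,\beta,\gamma$ denote the positive roots $\alpha_X=x_1-x_2$, $\beta_X=x_2-x_3$ and $\gamma=\alpha+\beta$. The closed chambers are $C_{ijl}=\{X\colon x_i\ge x_j\ge x_l\}$.

Besides \eqref{def}, we only use that $E_k$ is analytic on $\a\times\a$ and that
\begin{equation}\label{sym}
E_k(wX,w\lambda)=E_k(X,\lambda),\qquad E_k(tX,\lambda)=E_k(X,t\lambda)\qquad(w\in W,\ t\in\R),
\end{equation}
see \cite{deJeu}. Taking $\xi=X$ in \eqref{def} shows that, for all $X,\lambda\in\a$, the functions $f_w(t)=E_k(t\,wX,\lambda)$, $w\in W$, satisfy
\begin{equation}\label{ode}
t\,f_w'=\bigl(t\langle\lambda,wX\rangle-\kappa\bigr)f_w+\sum_{\alpha>0}k(\alpha)\,f_{\sigma_\alpha w},
\qquad f_w(0)=1.
\end{equation}

For $X,\lambda\in\overline{C^+}$ and $w\in W$, let
$$
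d_w=\langle\lambda,X-wX\rangle,\qquad\text{so that}\qquad d_{\sigma_\alpha w}=d_w+\al\,\alpha_{wX}.
$$
A \emph{chain} from $w$ is a sequence $w=w_0,w_1,\dots,w_m=\id$, $m\ge0$, in which each $w_{j+1}$ equals $\sigma_\alpha w_j$ for some root $\alpha$. Suppose that $X,\lambda\in C^+$. If $w\ne\id$, then $\alpha_{wX}<0$ for some $\alpha>0$, and hence $d_{\sigma_\alpha w}<d_w$. Repeating this, we find from every $w$ a \emph{descending} chain, one along which $d_{w_j}$ decreases. In particular $d_w\ge0$, and by continuity this remains true for $X,\lambda\in\overline{C^+}$. We define
\begin{equation}\label{Lambda}
\Lambda_w(X,\lambda)=\max_{\text{chains from }w}\ \prod_{j=0}^{m-1}\frac1{1+d_{w_j}},
\qquad X,\lambda\in\overline{C^+}.
\end{equation}
All factors are at most 1, so loops can be deleted and only chains with $m<N$ need be considered. Thus $\Lambda_w$ is continuous, and
\begin{equation}\label{values}
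\Lambda_\id=1,\qquad
\Lambda_{\sigma_\alpha}=\frac1{1+\al\alpha_X},\qquad
\Lambda_w=\frac{\max_{\alpha>0}\Lambda_{\sigma_\alpha w}}{1+d_w}\quad(w\ne\id).
\end{equation}

\section{Two comparison lemmas for the Dunkl kernel}

\begin{lemma}\label{shift}
For all $X,\lambda,\mu\in\a$, we have $E_k(X,\lambda)>0$ and
$$
E_k(X,\lambda+\mu)\le e^{\max_{w\in W}\langle\mu,wX\rangle}\,E_k(X,\lambda).
$$
\end{lemma}

\begin{proof}
By \eqref{ode}, each function $t^\kappa e^{-t\langle\lambda,wX\rangle}f_w(t)$ increases strictly from 0 as long as all the $f_v$, $v\in W$, are positive. So none of them can be the first to vanish, and $E_k>0$.

Let $g_w(t)=E_k(t\,wX,\lambda+\mu)$, let $h>\max_w\langle\mu,wX\rangle$ and put $\phi_w=e^{-th}g_w/f_w$. Choose $(w,t)\in W\times[0,1]$ maximizing $\phi_w(t)$. If $t>0$, then \eqref{ode} gives at this point
$$
0\le\frac{t\,\phi_w'}{\phi_w}=t\bigl(\langle\mu,wX\rangle-h\bigr)
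+\sum_{\alpha>0}k(\alpha)\,\frac{f_{\sigma_\alpha w}}{f_w}\Bigl(\frac{\phi_{\sigma_\alpha w}}{\phi_w}-1\Bigr)<0.
$$
Hence $t=0$ and $\phi_\id(1)\le1$. Now let $h$ decrease to $\max_w\langle\mu,wX\rangle$.
\end{proof}

\begin{lemma}\label{orbit}
For $X,\lambda\in C^+$ and $w\in W$, we have
$$
E_k(wX,\lambda)\asymp\Lambda_w(X,\lambda)\,E_k(X,\lambda).
$$
\end{lemma}

\begin{proof}
Put $r_w=f_w/f_\id$. We have to show that $r_w(1)\asymp\Lambda_w(X,\lambda)$.

{\bf Lower bound.} Lemma \ref{shift} with $\mu=\varepsilon\lambda$, $\varepsilon>0$, and \eqref{sym} give $f_w(t+\varepsilon t)\le e^{\varepsilon t\langle\lambda,X\rangle}f_w(t)$ for $t\ge0$. Hence $tf_w'\le t\langle\lambda,X\rangle f_w$. By \eqref{ode}, this means that $\sum_{\alpha>0}k(\alpha)f_{\sigma_\alpha w}\le(\kappa+td_w)f_w$. Therefore
\begin{equation}\label{neighbor}
r_{\sigma_\alpha w}(t)\lesssim(1+t\,d_w)\,r_w(t)\qquad(\alpha>0,\ w\in W,\ t\ge0).
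\end{equation}
Since $r_\id=1$, applying this with $t=1$ along a maximizing chain in \eqref{Lambda} gives $r_w(1)\gtrsim\Lambda_w(X,\lambda)$.

{\bf Upper bound.} Let
$$
L_w(t)=\max_{\text{chains from }w}\ \prod_{j=0}^{m-1}\Bigl(1+\frac{t\,d_{w_j}}{2\kappa}\Bigr)^{-1},
\qquad R=\max_{W\times[0,1]}\frac{r_w(t)}{L_w(t)}.
$$
As $L_w(1)\asymp\Lambda_w(X,\lambda)$, it is enough to show that $R\lesssim1$. Fix a point $(w,t)$ where $R$ is attained. If $t=0$ then $R=1$, so assume $t>0$.

The function $s^NL_w(s)$ is increasing, because only chains with $m<N$ matter. Hence, for $0\le s\le t$,
$$
s^Nr_w(s)\le R\,s^NL_w(s)\le R\,t^NL_w(t)=t^Nr_w(t),
$$
which implies $t\,r_w'(t)\ge-Nr_w(t)$. Next, placing $w$ in front of a chain from $\sigma_\alpha w$, we see that
$$
r_{\sigma_\alpha w}(t)\le R\,L_{\sigma_\alpha w}(t)
\le\Bigl(1+\frac{t\,d_w}{2\kappa}\Bigr)R\,L_w(t)=\Bigl(1+\frac{t\,d_w}{2\kappa}\Bigr)r_w(t).
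$$
With these two inequalities, \eqref{ode} gives
$$
-N\le\frac{t\,r_w'}{r_w}
=-t\,d_w+\sum_{\alpha>0}k(\alpha)\Bigl(\frac{r_{\sigma_\alpha w}}{r_w}-r_{\sigma_\alpha}\Bigr)
\le\kappa-\frac{t\,d_w}2 .
$$
So $t\,d_w\le2(N+\kappa)$. Along a descending chain from $w$, we then have $t\,d_{w_j}\lesssim1$ for all $j$. This implies $L_w(t)\gtrsim1$. By \eqref{neighbor}, it also implies $r_w(t)\lesssim r_{w_1}(t)\lesssim\dots\lesssim r_\id(t)=1$. Thus $R\lesssim1$.
\end{proof}

\section{Sharp estimates of the Dunkl kernel and of the heat kernel}

The following is the main theorem of \cite{GS}.

\begin{theorem}\label{sharp}
Let $\Sigma=A_2$, $k>0$, $\lambda\in\overline{C^+}$ and $X\in\a$. Put $a=\al\apx$, $b=\bl\bpx$ and $c=\gl\gpx$. Then
$$
E_k(X,\lambda)\asymp\frac{e^{\langle\lambda,X^+\rangle}}{(1+a)^{p_1}(1+b)^{p_2}(1+c)^{p_3}},
$$
where $p=(p_1,p_2,p_3)$ is as follows.
\begin{itemize}
\item[(i)] On $C_{123}$, $p=(k,k,k)$.
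\item[(ii)] On $C_{213}$, $p=(k+1,k,k)$. On $C_{132}$, $p=(k,k+1,k)$.
\item[(iii)] On $C_{231}$,
$$
p=\begin{cases}
(k+1,k+1,k)&\text{if }\al\le\bl,\\
(k,k+1,k+1)&\text{if }\al\ge\bl\text{ and }a\ge b,\\
(k+1,k,k+1)&\text{if }\al\ge\bl\text{ and }a\le b.
\end{cases}
$$
\item[(iv)] On $C_{312}$,
$$
p=\begin{cases}
(k+1,k+1,k)&\text{if }\bl\le\al,\\
(k,k+1,k+1)&\text{if }\bl\ge\al\text{ and }a\ge b,\\
(k+1,k,k+1)&\text{if }\bl\ge\al\text{ and }a\le b.
\end{cases}
$$
\item[(v)] On $C_{321}$, $p=(k,k,k+1)$.
\end{itemize}
\end{theorem}

All these cases are instances of a single estimate.

\begin{theorem}\label{general}
For every root system $\Sigma$ and every positive multiplicity $k$,
$$
E_k(wX,\lambda)\asymp\frac{e^{\langle\lambda,X\rangle}\,\Lambda_w(X,\lambda)}{\prod_{\alpha>0}(1+\al\alpha_X)^{k(\alpha)}},
\qquad X,\lambda\in\overline{C^+},\ w\in W.
$$
\end{theorem}

\begin{remark}
Since $\Lambda_w\le\Lambda_\id=1$, averaging over $w$ shows that the $W$-invariant Dunkl kernel satisfies the same estimate without the factor $\Lambda_w$. For $A_n$, this is the estimate of \cite{GSn}.
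\end{remark}

\begin{corollary}
For $X,Y\in\overline{C^+}$, $w\in W$ and $t>0$, the Dunkl heat kernel satisfies
$$
h_t(wX,Y)\asymp\frac{t^{-n/2}\,e^{-|X-Y|^2/(4t)}\,\Lambda_w(X,Y/(2t))}{\prod_{\alpha>0}(t+\alpha_X\alpha_Y)^{k(\alpha)}}.
$$
\end{corollary}

\begin{proof}
Insert Theorem \ref{general} in the following formula from \cite{Rheat}, where $C_k>0$ is a constant and $X,Y\in\a$:
\begin{equation}\label{heatR}
h_t(X,Y)=C_k\,t^{-n/2-\kappa}\,e^{-(|X|^2+|Y|^2)/(4t)}\,E_k\bigl(X,Y/(2t)\bigr).\qedhere
\end{equation}
\end{proof}

\section{Proof of the sharp estimates}

Both sides of Theorem \ref{general} are continuous, so we may assume that $X,\lambda\in C^+$. By Lemma \ref{orbit}, only the case $w=\id$ remains. We prove it in Section \ref{sec:pos} and then read off Theorem \ref{sharp}.

\subsection{The positive Weyl chamber}\label{sec:pos}

We join $0$ to $X$ by a broken line and integrate \eqref{def} along it.

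{\bf Step 1. The broken line.} Let $\alpha_1,\dots,\alpha_n$ be the simple roots and let $S=\max_i\langle\alpha_i,X\rangle$. Define $X(s)$, $0\le s\le S$, by
$$
\langle\alpha_i,X(s)\rangle=\min\bigl(s,\langle\alpha_i,X\rangle\bigr),\qquad i=1,\dots,n.
$$
(For $A_2$, this line follows the bisector of $C^+$ and then runs parallel to the wall nearest to $X$.) We have $X(0)=0$, $X(S)=X$, $X(s)\in C^+$ for $s>0$, and $|X(s)|\lesssim s$. Derivatives below are taken at points $s\in(0,S)$ which are not corners.

For $\alpha>0$, put $z_\alpha(s)=\al\,\alpha_{X(s)}$. The root $\alpha$ is a combination of simple roots with nonnegative coefficients, so $z_\alpha$ is nondecreasing. If $z_\alpha'(s)\neq0$, then some $\alpha_i$ with a positive coefficient satisfies $\langle\alpha_i,X(s)\rangle=s$. Therefore
\begin{equation}\label{moving}
z_\alpha'(s)\ne0\quad\Longrightarrow\quad|X(s)|\lesssim s\lesssim\alpha_{X(s)}.
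\end{equation}

{\bf Step 2. The reflected terms.} Let $q_\alpha(s)=E_k(\sigma_\alpha X(s),\lambda)/E_k(X(s),\lambda)$. We claim that
\begin{equation}\label{key}
\Bigl|\,q_\alpha-\frac1{1+z_\alpha}\Bigr|\lesssim\frac{z_\alpha}{(1+z_\alpha)^2}
\qquad\text{wherever }z_\alpha'\ne0.
\end{equation}
If $z_\alpha\ge1$, this holds because $q_\alpha\asymp1/(1+z_\alpha)$, by Lemma \ref{orbit} and \eqref{values}. Let $z_\alpha\le1$. By \eqref{sym}, the numerator of $q_\alpha$ equals $E_k(X(s),\lambda-\al\,\alpha)$. Lemma \ref{shift}, applied in both directions, and \eqref{moving} give
$$
|\log q_\alpha|\le\sqrt2\,\al\,|X(s)|\lesssim z_\alpha .
$$
So both $q_\alpha$ and $1/(1+z_\alpha)$ are $1+O(z_\alpha)$, and \eqref{key} follows.

{\bf Step 3. Integration.} Consider the continuous, piecewise smooth function
$$
G(s)=\log E_k(X(s),\lambda)-\langle\lambda,X(s)\rangle+\sum_{\alpha>0}k(\alpha)\log\bigl(1+z_\alpha(s)\bigr).
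$$
We have $G(0)=0$, and \eqref{def} with $\xi=X'(s)$ gives
$$
G'=\sum_{\alpha>0}k(\alpha)\Bigl(\frac{z_\alpha'}{z_\alpha}\,(q_\alpha-1)+\frac{z_\alpha'}{1+z_\alpha}\Bigr)
=\sum_{\alpha>0}k(\alpha)\,\frac{z_\alpha'}{z_\alpha}\Bigl(q_\alpha-\frac1{1+z_\alpha}\Bigr).
$$
Since $z_\alpha'\ge0$, it follows from \eqref{key} that
$$
|G(S)|\lesssim\sum_{\alpha>0}k(\alpha)\int_0^S\frac{z_\alpha'(s)\,ds}{(1+z_\alpha(s))^2}\le\kappa .
$$
Thus $e^{G(S)}\asymp1$, which is the case $w=\id$. Theorem \ref{general} is proved.\qed

\subsection{The Weyl chambers $C_{123}$, $C_{213}$, $C_{132}$ and $C_{321}$}

From now on $\Sigma=A_2$ and $X=wX^+$. By Theorem \ref{general},
$$
E_k(X,\lambda)\asymp\frac{e^{\langle\lambda,X^+\rangle}\,\Lambda_w(X^+,\lambda)}{(1+a)^k(1+b)^k(1+c)^k}.
$$
These four chambers correspond to $w=\id$, $\sigma_\alpha$, $\sigma_\beta$ and $\sigma_\gamma$. By \eqref{values}, $1/\Lambda_w$ equals $1$, $1+a$, $1+b$ and $1+c$ respectively. This gives (i), (ii) and (v).

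\subsection{The Weyl chambers $C_{231}$ and $C_{312}$}

Here $w$ is a rotation, so $\sigma_\alpha w$, $\sigma_\beta w$ and $\sigma_\gamma w$ are the three reflections. As $c\ge a+b$, \eqref{values} gives
$$
1/\Lambda_w=(1+d_w)\bigl(1+\min(a,b)\bigr).
$$
We have $X^+=(x_2,x_3,x_1)$ on $C_{231}$ and $X^+=(x_3,x_1,x_2)$ on $C_{312}$, whence
$$
d_w=\langle\lambda,X^+-X\rangle=
\begin{cases}
\al\apx+\gl\bpx&\text{on }C_{231},\\
\gl\apx+\bl\bpx&\text{on }C_{312}.
\end{cases}
$$
Note that $\gl\asymp\max(\al,\bl)$. On $C_{231}$ with $\al\le\bl$, and on $C_{312}$ with $\bl\le\al$, we get $d_w\asymp a+b\asymp\max(a,b)$, so that
$$
1/\Lambda_w\asymp(1+a)(1+b).
$$
On $C_{231}$ with $\al\ge\bl$, and on $C_{312}$ with $\bl\ge\al$, we get $d_w\asymp\gl(\apx+\bpx)=c$, so that
$$
1/\Lambda_w\asymp(1+c)\bigl(1+\min(a,b)\bigr).
$$
This gives (iii) and (iv) and completes the proof of Theorem \ref{sharp}.\qed

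\begin{thebibliography}{99}

\bibitem{ABDH} J.-P. Anker, N. Ben Salem, J. Dziuba\'nski, N. Hamda. \textit{The Hardy space $H^1$ in the rational Dunkl setting}, Constr. Approx. 42 (2015), 93--128.

\bibitem{AT} J.-P. Anker, B. Trojan. \textit{Optimal bounds for the Dunkl kernel in the dihedral case}, arXiv:2310.14830, 2023.

\bibitem{DH} J. Dziuba\'nski, A. Hejna. \textit{Upper and lower bounds for Dunkl heat kernel}, arXiv:2111.03513, 2021.

\bibitem{GS} P. Graczyk, P. Sawyer. \textit{A formula and sharp estimates for the Dunkl kernel for the root system $A_2$}, J. Lie Theory 34 (2024), no.~3; arXiv:2308.01388.

\bibitem{GSn} P. Graczyk, P. Sawyer. \textit{Sharp estimates for $W$-invariant Dunkl and heat kernels in the $A_n$ case}, Bull. Sci. Math. 186 (2023), 103271.

\bibitem{deJeu} M. de Jeu. \textit{The Dunkl transform}, Invent. Math. 113 (1993), 147--162.

\bibitem{Langen} L. Langen. \textit{Uniform bounds on the Dunkl kernel}, arXiv:2607.02176, 2026.

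\bibitem{Rheat} M. R\"osler. \textit{Generalized Hermite polynomials and the heat equation for Dunkl operators}, Comm. Math. Phys. 192 (1998), 519--542.

\bibitem{Rpos} M. R\"osler. \textit{Positivity of Dunkl's intertwining operator}, Duke Math. J. 98 (1999), 445--463.

\bibitem{RdJ} M. R\"osler, M. de Jeu. \textit{Asymptotic analysis for the Dunkl kernel}, J. Approx. Theory 119 (2002), 110--126.

\end{thebibliography}
\end{document}
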